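\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,framed,booktabs,xspace}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LCL}{{\upshape\sffamily LCL}\xspace}
\newcommand{\LOCAL}{{\upshape\sffamily LOCAL}\xspace}
\newcommand{\CONGEST}{{\upshape\sffamily CONGEST}\xspace}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\side}{side}

\begin{document}

\begin{flushleft}
{\huge\bfseries The Limits of Derandomization\\[4pt] with Small Messages\par}
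\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quote}
\textbf{Abstract.}
In the \LOCAL model, every locally checkable problem that has a polylogarithmic randomized algorithm also has a polylogarithmic deterministic one. It has been open whether the same is true in the \CONGEST model. We show that it is not. We construct a locally checkable labeling problem (\LCL) that randomized \CONGEST algorithms solve in $O(\log n)$ rounds, while its deterministic \CONGEST complexity is $\Theta(n/\log^2 n)$. We also show that $\log n$ is exactly where derandomization breaks down: every \LCL with randomized complexity $o(\log n)$ can be solved deterministically in $\polylog n$ \CONGEST rounds. This includes the Lov\'asz local lemma with constant degree, constant-size variables and a polynomial criterion.
\end{quote}

\section{Introduction}

One of the main theorems about distributed graph algorithms says that randomness is worth at most a polylogarithmic factor. If the solutions of a problem can be verified locally, then any randomized algorithm for it in the \LOCAL model can be made deterministic with a $\polylog n$ slowdown \cite{GKM17,GHK18,RG20}. The simulation collects entire clusters of the network at single nodes, and so it needs very large messages. Is there such a theorem in the \CONGEST model, where a message holds only $O(\log n)$ bits?

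We show that there is not, even for the most restricted kind of locally checkable problems, and we determine where the failure begins. The table gives the deterministic complexity of these problems in terms of their randomized complexity.

\begin{center}
\begin{tabular}{@{}lcc@{}}
\emph{Randomized} & \emph{Deterministic \CONGEST} & \emph{Deterministic \LOCAL}\\
\emph{\CONGEST} & \emph{(this paper)} & \emph{(known)}\\
\midrule
$o(\log n)$ & always $\polylog n$ & always $\polylog n$\\[2pt]
$O(\log n)$ & can be $\Theta(n/\log^2 n)$ & always $\polylog n$\\
\bottomrule
\end{tabular}
\end{center}

\paragraph{Locally checkable labelings.}
An \LCL problem \cite{NS95} asks for constant-size output labels on a bounded-degree graph with constant-size input labels, subject to constraints of constant radius. This is the most demanding setting for a counterexample. A solution can be verified deterministically in $O(1)$ \CONGEST rounds, and there is no promise on the input. A counterexample among \LCL{}s therefore rules out a derandomization theorem for every more liberal notion of local checkability as well.

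\paragraph{Prior work on derandomization.}
Randomness can reduce the complexity of an \LCL from $\Theta(\log n)$ to $\Theta(\log\log n)$ \cite{BFH16,CKP19}, and there are further examples with a ratio of $\Theta(\log n/\log\log n)$ \cite{BBOS20}. In all of these examples the deterministic complexity is polylogarithmic. In \CONGEST, individual problems such as maximal independent set and coloring have been derandomized, each by its own argument \cite{CPS20,BKM20}. Maus and Uitto \cite[Section~1.2]{MU21} describe a general derandomization theorem for \CONGEST as ``the holy grail''. A polynomial separation between randomized and deterministic \CONGEST is known for a global decision problem based on equality testing \cite{CKP17}. To our knowledge, no superpolylogarithmic deterministic lower bound was known for any \LCL with a polylogarithmic randomized \CONGEST algorithm.

\paragraph{Prior work on \LCL{}s with small messages.}
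Balliu, Censor-Hillel, Maus, Olivetti and Suomela \cite{BCMOS21} proved that bandwidth is irrelevant for \LCL{}s on trees, and that on general graphs some \LCL takes $O(\log n)$ rounds in \LOCAL but $\Omega(\sqrt n/\log^2 n)$ rounds in \CONGEST. Their lower bound holds for randomized algorithms too, so it does not separate randomness from determinism. Related constructions show that shared randomness is stronger than private randomness in \LOCAL \cite{BGK25}.

Below $\log n$, the central problem is the Lov\'asz local lemma (LLL) \cite{CP19}. It is well studied in \LOCAL \cite{FG17,RG20,FGH26}, and there are fast randomized \CONGEST algorithms for constant degree \cite{MU21} and for special classes of instances \cite{HMP24}. Halld\'orsson, Maus and Peltonen \cite{HMP24} note that no deterministic \CONGEST algorithm is known.

\subsection{Our Contributions}

Our main result (Theorem~\ref{thm:sep}) is the following.
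\begin{framed}
\centering
There is an \LCL that takes $O(\log n)$ rounds in randomized \CONGEST\\ and $\Theta(n/\log^2 n)$ rounds in deterministic \CONGEST.
\end{framed}
\noindent
The same problem takes $O(\log n)$ rounds in deterministic \LOCAL. So either random bits or large messages make it easy, and with neither it is almost as hard as an \LCL can be: every solvable \LCL can be solved in $O(n)$ deterministic \CONGEST rounds by collecting the graph at one node.

Our second result (Theorem~\ref{thm:derand}) shows that the bound $O(\log n)$ cannot be lowered in any such separation.
\begin{framed}
\centering
Every \LCL that takes $o(\log n)$ rounds in randomized \LOCAL\\ takes $\polylog n$ rounds in deterministic \CONGEST.
\end{framed}
\noindent
In particular, we obtain a deterministic polylogarithmic \CONGEST algorithm for constant-size LLL instances of the kind solved with randomness in \cite{MU21} (Corollary~\ref{cor:lll}).

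\paragraph{Open questions.}
Our separating problem is artificial, and its alphabets are enormous constants. We do not know whether a previously studied problem behaves in the same way, or whether $n/\log^2 n$ can be raised to $n$. We have not optimized the exponent of the logarithm in Theorem~\ref{thm:derand}.

\subsection{Road Map, Key Techniques, and New Ideas}

\paragraph{Derandomization below $\log n$ (Section~\ref{sec:derand}).}
The usual LLL algorithms first shatter the graph into components of logarithmic size and then solve each component separately. The second step is easy to do with small messages in polylogarithmic time. The first step is the obstacle. Beck's deterministic version of it \cite{Bec91} uses a potential that sums over connected sets of logarithmic size, and evaluating this potential requires a node to see a ball that may contain the whole graph.

We shatter repeatedly, each time using only the connected sets that lie in small balls. If every ball of radius $t$ in the unsolved part of the graph has polylogarithmic size, then so does every ball of radius $O(t)$. Nodes can therefore afford to evaluate a potential that enforces the \emph{original} size bound at radius $2t$. After $O(\log\log n)$ such doublings, all components are small.

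\paragraph{Separation at $\log n$ (Section~\ref{sec:sep}).}
Our starting point is the key idea behind the separation in \cite{BCMOS21}. One embeds a communication bottleneck, in the spirit of \cite{DHK12}, in a tree-like graph of logarithmic diameter whose shape is locally checkable. One then removes the promise by letting the nodes either solve the intended problem or output pointers that lead to an error in the shape. We need three further ingredients.

The first is a task that is hard only for deterministic algorithms. In any orientation of a bounded-degree graph, a constant fraction of the nodes have outdegree at most their indegree, so sampling finds one. We let the direction of each edge depend on data from both sides of the bottleneck, and show that on an expander a deterministic protocol needs $\Omega(n)$ bits. Search problems with many solutions were used to separate randomized from deterministic decision trees in \cite{LNNW95}. Our proof is an instance of Razborov's rank method \cite{Raz90}, in the form developed in \cite{PR18,dRMN20} for lifting degree bounds, and our degree bound is of the type proved in \cite{AR01}. We give a short direct argument for the case that we need.

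The second ingredient lets us place an expander in a locally checkable structure. A node cannot check that an arbitrary edge between two leaves stays inside one tree. It can check that the edge lies below an edge between the two parents, as in the augmented trees of \cite{Kai03}. Iterated $2$-lifts \cite{MSS15} provide expanders of exactly this form, at a constant-factor cost in size.

The third ingredient is a system of error pointers that follow only tree edges. They can be computed by a short breadth-first search, and hence with small messages.

\section{Preliminaries \& Definitions}

Logarithms are to base $2$. We write $N[v]$ for the closed neighborhood of $v$ and $N[S]=\bigcup_{v\in S}N[v]$. The graph $G^k$ joins distinct nodes that are at distance at most $k$ in $G$.

\paragraph{\LCL problems.}
An \LCL consists of a degree bound $\Delta$, finite sets of input and output labels, a radius $r$, and a list of allowed labeled radius-$r$ balls. Labels are placed on nodes and on half-edges. An instance is \emph{any} connected simple graph of maximum degree at most $\Delta$ with \emph{any} input labeling. A solution is an output labeling in which every ball is allowed.

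\paragraph{Models.}
Computation proceeds in synchronous rounds, and in each round a node may send a message to each neighbor. Messages are unbounded in \LOCAL and have $O(\log n)$ bits in \CONGEST. We follow the conventions of \cite{BCMOS21,MU21}. An algorithm is given an upper bound $n$ on the number of nodes. A deterministic algorithm has unique identifiers of $O(\log n)$ bits. A randomized algorithm has no identifiers, uses a finite number of private random bits per node, and fails with probability at most $1/n$.

\paragraph{Known tools.}
We use the local lemma \cite{EL75}: events on independent variables can all be avoided if each has probability at most $p$, each shares variables with at most $D$ others, and $ep(D+1)\le1$. We use Linial's algorithm \cite{Lin92}, which colors a graph of maximum degree $D$ with $O(D^2)$ colors in $O(\log^* n)$ deterministic \CONGEST rounds. We also use the standard fact that such a graph has at most $(eD)^k$ connected $k$-node sets containing a given node. Finally, we need two theorems.

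\begin{theorem}[\cite{CP19,FG17,RG20}]\label{thm:speedup}
An \LCL that has a randomized $o(\log n)$-round \LOCAL algorithm also has a randomized $(\log\log n)^{O(1)}$-round \LOCAL algorithm.
\end{theorem}

A \emph{$2$-lift} of a graph replaces each node by two copies, and each edge by a perfect matching between the copies of its endpoints.

\begin{theorem}[\cite{MSS15}]\label{thm:mss}
For every $D\ge3$ there are $D$-regular bipartite graphs $X_0=K_{D,D},X_1,X_2,\dots$ such that $X_{i+1}$ is a $2$-lift of $X_i$, and the second largest adjacency eigenvalue of each $X_i$ is at most $2\sqrt{D-1}$.
\end{theorem}

\section{Derandomization: The \texorpdfstring{\boldmath$o(\log n)$}{o(log n)} Region}\label{sec:derand}

\begin{theorem}[sublogarithmic derandomization]\label{thm:derand}
Let $\Pi$ be an \LCL that has a randomized $o(\log n)$-round \LOCAL algorithm. Then $\Pi$ has a deterministic $\polylog n$-round \CONGEST algorithm.
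\end{theorem}

In this section $n$ is sufficiently large; smaller instances are solved by brute force. The main work is in the following lemma, which solves LLL instances with a great deal of slack. We first derive the theorem from it, and then prove it in Section~\ref{ssec:lll}.

\begin{lemma}[LLL with large slack]\label{lem:lll}
Let $2\le d\le\log n$, and let $H$ be a network with at most $n$ nodes and maximum degree at most $d$. Each node owns at most $\log n$ independent uniform bits. Each node $v$ knows a $\polylog n$-bit description of an event $\mathcal E_v$ that is determined by the bits owned by $N[v]$ and has probability at most
\[
p=(d+1)^{-60\log\log n}.
\]
Then values of the bits that avoid all events can be found deterministically in $\polylog n$ \CONGEST rounds on $H$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:derand}: Reducing to the Local Lemma}

The variables of our LLL instance will be the random bits of a fast algorithm. We limit their number by a variant of Newman's argument \cite{New91}.

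\begin{lemma}\label{lem:newman}
Let $n_0$ be a sufficiently large power of two. Suppose that a randomized \LOCAL algorithm solves an \LCL on instances with at most $n_0$ nodes with failure probability at most $1/n_0$. Then there is an algorithm with the same running time that uses $6\log n_0$ random bits per node and fails with probability at most $3/n_0$ on these instances.
\end{lemma}
\begin{proof}
Draw a table of $t=n_0^6$ independent random strings for the given algorithm. For a fixed instance, let $f$ be the failure probability when the nodes use uniformly random \emph{distinct} entries of the table. As a function of the table, $f$ has expectation at most $1/n_0$, and changing one entry changes it by at most $n_0/t$. By McDiarmid's inequality, $\Pr[f>2/n_0]\le\exp(-2t/n_0^4)=\exp(-2n_0^2)$. There are $2^{O(n_0\log n_0)}$ port-numbered instances, so some table has $f\le2/n_0$ for all of them. Fix this table, and let each node choose an entry independently. Two nodes choose the same entry with probability at most $n_0^2/t\le1/n_0$.
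\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derand}]
Let $\Pi$ have radius $r$ and degree bound $\Delta\ge2$. Put $n_0=2^{\lceil\log\log n\rceil^2}$. Theorem~\ref{thm:speedup} and Lemma~\ref{lem:newman} give an algorithm $\mathcal A$ for instances with at most $n_0$ nodes that runs in $T=(\log\log\log n)^{O(1)}$ rounds, uses $6\log n_0\le\log n$ random bits per node, and fails with probability at most $3/n_0$. Let $\rho=T+r+1$ and $d=\Delta^{\rho+1}$. Since $\log d=o(\log\log n)$, we have
\[
d\le\log n\le n_0\qquad\text{and}\qquad 3/n_0\le(d+1)^{-60\log\log n}.
\]

As in \cite{CP19}, we run $\mathcal A$ on an instance $G$ that is larger than it expects, namely one with up to $n$ nodes. Let $\mathcal E_v$ be the event that the constraint at $v$ is violated. The radius-$\rho$ ball around $v$ has at most $d\le n_0$ nodes, so it is itself a legal instance for $\mathcal A$. Nodes within distance $r$ of $v$ behave in the same way in this ball and in $G$. Hence the execution is well defined and $\Pr[\mathcal E_v]\le3/n_0$.

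The ball, with its identifiers, describes $\mathcal E_v$ in $O(d\log n)$ bits. One round on $H=G^\rho$ can be simulated in $O(\rho d^2)$ rounds on $G$. We may therefore apply Lemma~\ref{lem:lll} to $H$. Afterwards each node collects its ball together with the chosen bits and computes its output under $\mathcal A$.
\end{proof}

\begin{corollary}\label{cor:lll}
Fix constants $d,q\ge2$. Consider LLL instances in which the network is the dependency graph and has maximum degree at most $d$, each event depends on at most $q$ variables, each variable is uniform on at most $q$ values, and each event has probability less than $(ed)^{-8}$. These instances can be solved deterministically in $\polylog n$ \CONGEST rounds.
\end{corollary}
\begin{proof}
Assign each variable to one of its events. Constant-size input labels can then describe the variables of each node, and its event as a function of the variables of its closed neighborhood. For an arbitrary labeling, call an event \emph{admissible} if its description is well formed, it satisfies the bounds above, and it shares variables with at most $d$ other well-formed events. Avoiding all admissible events is an \LCL. The admissible events always form an instance to which the randomized $(\log\log n)^{O(1)}$-round algorithm of \cite[Theorem~1.1]{MU21} applies, with constant simulation overhead. Now use Theorem~\ref{thm:derand}.
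\end{proof}

\subsection{Proof of Lemma~\ref{lem:lll}: Shattering by Radius Doubling}\label{ssec:lll}

Define
\[
k=\lfloor\log n\rfloor+1,\qquad s=k(d+1)^3,\qquad L=2e(d+1)^8,\qquad p_i=(2L)^ip.
\]
The algorithm sets bits in stages and never changes a bit that has been set. We write $\pi_v$ for the probability of $\mathcal E_v$ conditioned on the bits set so far. Let $U_i$ be the set of nodes that still own an unset bit after $i$ stages, and let $F_i$ be the subgraph of $H^2$ induced by $U_i$. After $i$ stages the following will hold.
\begin{enumerate}[label=(I\arabic*),noitemsep]
\item $\pi_v\le p_i$ for every node $v$.
\item Every ball of radius $2^i$ in $F_i$ has at most $s$ nodes.
\end{enumerate}
Both hold for $i=0$, because $d^2+1\le s$. We perform $i^*=\lceil\log s\rceil\le5\log\log n$ stages.

\paragraph{\boldmath Stage $i+1$.}
Let $\theta=Lp_i$, and call $v$ \emph{dangerous} if $\pi_v\ge\theta$. A \emph{witness} is a set $W$ of $k$ nodes such that
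\begin{itemize}[noitemsep]
\item the nodes of $W$ are at pairwise distance at least $3$ in $H$,
\item $W$ is connected in $H^8$, and
\item $W\subseteq N[B]$ for some ball $B$ of radius $2^{i+1}$ in $F_i$, where neighborhoods are taken in $H$.
\end{itemize}
The first two conditions are the usual ones \cite{Bec91,Alo91}. The third is what keeps the messages small. Let
\[
\Phi=\sum_{W\text{ witness}}\ \prod_{v\in W}\frac{\pi_v}{\theta}.
\]
We visit each unset bit once. If its owner $u$ has a dangerous node in $N[u]$, we leave the bit unset. Otherwise we give it a value that does not increase $\Phi$. Such a value exists: the bit affects only events in $N[u]$, a witness contains at most one node of $N[u]$, and so $\Phi$ is the average of its two possible new values.

\begin{claim}\label{cl:inv}
The stage establishes \textup{(I1)} and \textup{(I2)} for $i+1$, whatever the order of the visits.
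\end{claim}
\begin{proof}
Initially no node is dangerous. Setting a bit at most doubles $\pi_v$, and $\pi_v$ does not change once $v$ is dangerous. So $\pi_v<2\theta=p_{i+1}$ throughout, which is (I1).

There are at most $n(e(d+1)^8)^k$ witnesses. At the start of the stage, and hence also at its end,
\[
\Phi\le n\bigl(e(d+1)^8/L\bigr)^k=n2^{-k}<1 .
\]
Thus no witness consists entirely of dangerous nodes at the end.

Suppose that a ball $B'$ of radius $2^{i+1}$ in $F_{i+1}$ has more than $s$ nodes. It is contained in the ball $B$ of $F_i$ with the same center and radius. Each $u\in B'$ owns an unset bit, so we can choose a dangerous node $v(u)\in N[u]$. Let $W'$ be a maximal subset of $\{v(u):u\in B'\}$ whose nodes are at pairwise distance at least $3$ in $H$. Every node of $B'$ is within distance $3$ of $W'$, so $|W'|\ge|B'|/(d+1)^3>k$. Every node of $W'$ is within distance $1$ of $B'$, and $B'$ is connected in $H^2$. Hence $W'$ is connected in $H^{3+2+3}=H^8$. Any connected $k$-node subset of $W'$ lies in $N[B]$, and so it is a witness of dangerous nodes. This is a contradiction.
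\end{proof}

\begin{claim}\label{cl:impl}
For $i<i^*$, stage $i+1$ can be executed in $\polylog n$ \CONGEST rounds.
\end{claim}
\begin{proof}
By (I2), a ball of radius $j2^i$ in $F_i$ has at most $s^j$ nodes. Also $2^i\le s$, and $s$ and $d$ are polylogarithmic. So in $\polylog n$ rounds, every node of $U_i$ can flood a message of $\polylog n$ bits to distance $6\cdot2^i$ in $F_i$: there are $O(s)$ steps, and each node forwards messages from at most $s^6$ sources.

The bits of $u\in U_i$ affect only the terms of $\Phi$ whose witnesses meet $N[u]$. Suppose that $W\subseteq N[B]$ is such a witness. Then $u$ is within distance $2$ of $B$ in $H$, and so it is within distance $2^{i+1}+1$ of the center of $B$ in $F_i$. This has two consequences.

First, $B$ lies in the ball $B_u$ of radius $5\cdot2^i$ around $u$ in $F_i$. Node $u$ can evaluate all relevant terms once it knows the edges, the events, the membership in $U_i$ and the current bits within distance $5$ of $B_u$ in $H$. One flood delivers this information.

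Second, two nodes of $U_i$ that affect the same term or the same event are within distance $2^{i+2}+2\le6\cdot2^i$ in $F_i$. Using one flood per round of Linial's algorithm, we color the graph $F_i^{6\cdot2^i}$ with $O(s^{12})$ colors. We then process the colors one at a time. All nodes of the current color collect their information and visit their own bits. Their decisions do not interact, so the result is that of a sequential execution.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lll}]
Run the $i^*$ stages. As $2^{i^*}\ge s$, invariant (I2) implies that every component of $F_{i^*}$ has at most $s$ nodes. The unset bits of any one event belong to a single component. Each event shares bits with at most $d^2$ others, and since $2L\le(d+1)^{11}$,
\[
e(d^2+1)\,p_{i^*}\le(d+1)^{3+55\log\log n}\,p\le1 .
\]
In particular, an event with no unset bit is already avoided. By the local lemma, the bits of each component can be completed so that all events depending on them are avoided. The nodes of a component collect these events and the bits already set in $\polylog n$ rounds, and choose the lexicographically first such completion.
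\end{proof}

\section{Separation of Randomized and Deterministic CONGEST}\label{sec:sep}

\begin{theorem}[separation]\label{thm:sep}
There is an \LCL $\Pi$ that can be solved in $O(\log n)$ rounds by a randomized \CONGEST algorithm and in $O(\log n)$ rounds by a deterministic \LOCAL algorithm, and whose deterministic \CONGEST complexity is $\Theta(n/\log^2 n)$.
\end{theorem}

We first describe the intended instances and show how to recognize them locally. We then define $\Pi$ and prove the upper and lower bounds. Throughout,
\[
\Delta=69,\qquad R=2^{80},\qquad \Sigma=\{1,\dots,R\}^{64},\qquad K=\{0,\dots,\Delta\}.
\]

\subsection{The Graph Family}

The input of a node is a \emph{value} in $\Sigma$. The input of a half-edge is one of $\mathsf{Par}$, $\mathsf{Ch}_0$, $\mathsf{Ch}_1$, $\mathsf{Head}$, or $\mathsf{Tail}(\tau)$ for a \emph{test} $\tau\subseteq\Sigma$.

An edge $\{u,v\}$ labeled $\mathsf{Ch}_c$ at $u$ and $\mathsf{Par}$ at $v$ is \emph{vertical}; we call $u$ a \emph{parent} of $v$, and $v$ a \emph{$c$-child} of $u$. An edge labeled $\mathsf{Tail}(\tau)$ at one end and $\mathsf{Head}$ at the other is \emph{horizontal}. All other edges are \emph{malformed}. A \emph{root} is a node without parents, and a \emph{leaf} is a node without children. These terms make sense for every input.

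\begin{definition}[Tower]
An instance is a \emph{tower} of height $h\ge1$ if the following hold.
\begin{itemize}[noitemsep]
\item No edge is malformed.
\item The vertical edges form a spanning complete binary tree of height $h$, in which each inner node has one $0$-child and one $1$-child.
\item Horizontal edges join nodes of equal depth, and the nodes of each depth (a \emph{level}) are connected by them.
\end{itemize}
\end{definition}

In a tower, the subtree of the $0$-child of the root is \emph{side $\sA$}, and that of the $1$-child is \emph{side $\sB$}. The \emph{address} of a node at depth $j\ge1$ is the string of $j-1$ child indices that leads to it from the top of its side. The two nodes with a given address are \emph{twins}.

Let $\Gamma$ be the graph induced by the leaves of side $\sA$. We direct its edges as follows. An edge labeled $\mathsf{Tail}(\tau)$ at $u$ and $\mathsf{Head}$ at $v$ goes from $u$ to $v$ if the value of the \emph{twin} of $u$ lies in $\tau$, and from $v$ to $u$ otherwise. A node of $\Gamma$ is \emph{light} if its outdegree is at most its indegree. The intended task is to select a light node.

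\begin{observation}\label{obs:dense}
In every tower, at least a $1/(\Delta+1)$ fraction of the nodes of $\Gamma$ are light.
\end{observation}
\begin{proof}
Outdegree minus indegree sums to zero over $\Gamma$. It is at least $-\Delta$ at a light node and at least $1$ at every other node.
\end{proof}

\subsection{Local Checkability}

A node $u$ is \emph{sound} if it satisfies the following conditions, and \emph{faulty} otherwise.
\begin{enumerate}[label=(\alph*),noitemsep]
\item No edge at $u$ is malformed, $u$ has at most one parent, and $u$ is either a leaf or has exactly one $0$-child and exactly one $1$-child.
\item If $u$ is a root, then it is not a leaf and has no horizontal edges.
\item If $u$ has two children, then they are horizontal neighbors.
\item Each horizontal neighbor $v$ of $u$ is a leaf if and only if $u$ is. If they are not leaves, then some child of $u$ is a horizontal neighbor of some child of $v$.
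\item Each horizontal neighbor of $u$ has a parent that is either the parent of $u$ or a horizontal neighbor of the parent of $u$.
\end{enumerate}
An instance is \emph{valid} if all of its nodes are sound. The next lemma shows both that valid instances are towers and that, in an invalid instance, every node is close to a fault.

\begin{lemma}\label{lem:structure}
Let $G$ be an instance with at most $n$ nodes, and let $\ell=\lfloor\log n\rfloor$. Suppose that some node $u$ cannot reach a faulty node along at most $2\ell+2$ vertical edges. Then $G$ is valid and is a tower of height at most $\ell$.
\end{lemma}
\begin{proof}
Let $w$ be reachable from $u$ by at most $\ell+1$ parent steps. Let $D_j$ be the set of nodes reachable from $w$ by exactly $j$ child steps. For $j\le\ell+1$, all nodes of $D_j$ are sound.

We claim that, for $j\le\ell+1$, a nonempty $D_j$ has $2^j$ nodes and induces a connected graph of horizontal edges. This is clear for $j=0$. If it holds for some $j\le\ell$, then by (d) either all nodes of $D_j$ are leaves or none is. In the second case, (a) gives $|D_{j+1}|=2|D_j|$, and (c) and (d) show that $D_{j+1}$ is connected. This proves the claim.

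Since $2^{\ell+1}>n$, there is a $j\le\ell$ such that $D_j$ is nonempty and consists of leaves. The sets $D_0,\dots,D_j$ are disjoint, since their nodes reach leaves in different numbers of child steps. So the descendants of $w$ form a complete binary tree of sound nodes, of height at most $\ell$, with connected levels.

Each parent step increases this height by one. Starting from $u$, we therefore reach a root within $\ell$ steps. Let $\mathcal T$ be its tree. By (b) it has height at least $1$, and by (a) no vertical or malformed edge leaves it. We show by induction on $j$ that every horizontal neighbor of a node of $\mathcal T$ at depth $j$ is in $\mathcal T$ at depth $j$. For $j=0$ there are none, by (b). For $j\ge1$, condition (e) and the induction hypothesis show that the neighbor is a child of a node of $\mathcal T$ at depth $j-1$. Hence no edge leaves $\mathcal T$, and $\mathcal T$ spans the connected graph $G$.
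\end{proof}

\subsection{The LCL Problem \texorpdfstring{\boldmath$\Pi$}{Pi}}

Each node $u$ outputs one of three things: the label $\mathsf{Error}$, a \emph{pointer} along one of its vertical edges, or a \emph{work label}. A work label has four fields:
\[
\side(u)\in\{\sA,\sB\},\qquad I(u)\subseteq K,\qquad a(u)\in\{0,1\}^K,\qquad \sigma(u)\in\Sigma^K .
\]
Informally, there is a token for each $i\in K$. Token $i$ travels down both sides, steered by the bits $a_i$, and $\sigma_i$ reports the value that it finds on side $\sB$. The set $I(u)$ lists the tokens that pass through $u$. The constraints are as follows.
\begin{enumerate}[label=(\arabic*),noitemsep]
\item Only faulty nodes may output $\mathsf{Error}$.
\item If $u$ points to $v$, then $v$ outputs $\mathsf{Error}$ or points to a node other than $u$.
\item If $u$ outputs a work label, then $u$ is sound, all its neighbors output work labels, and (4)--(7) hold at $u$.
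\item We have $\sigma(u)=\sigma(v)$ for every neighbor $v$, and $a(u)=a(v)$ for every horizontal neighbor $v$.
\item Let $u$ be the $c$-child of $w$. If $w$ is a root, then $I(u)=K$, and $\side(u)$ is $\sA$ for $c=0$ and $\sB$ for $c=1$. Otherwise $\side(u)=\side(w)$ and $I(u)=\{i\in I(w):a_i(u)=c\}$.
\item If $u$ is a leaf with $\side(u)=\sB$, then $\sigma_i(u)$ is the value of $u$ for every $i\in I(u)$.
\item Suppose that $u$ is a leaf with $\side(u)=\sA$ and $0\in I(u)$. Let $S$ consist of $u$ and its horizontal neighbors $v$ with $\side(v)=\sA$. Then $I(v)\ne\emptyset$ for all $v\in S$. Moreover, $u$ is light when its edges to $S$ are directed as if the twin of each $v\in S$ had the value $\sigma_{\min I(v)}(u)$.
\end{enumerate}
The alphabets are finite and the constraints have constant radius, so $\Pi$ is an \LCL.

\begin{lemma}\label{lem:meaning}
Let $G$ be a valid instance.
\begin{enumerate}[label=\textup{(\roman*)},noitemsep]
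\item In every solution, all nodes output work labels, exactly one leaf $u$ of side $\sA$ has $0\in I(u)$, and this leaf is light.
\item Let $u$ be a light leaf. Suppose that all nodes know their own position in the tree, the addresses of $u$ and of its neighbors in $\Gamma$, and the values of the twins of these leaves. Then they can output a solution without communication.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:structure}, $G$ is a tower; let $h$ be its height. By (1), no node outputs $\mathsf{Error}$. By (2), a pointer would then start an infinite non-backtracking walk in a finite tree. So all outputs are work labels.

By (4), $\sigma$ is the same at all nodes, and $a$ is constant on each level. Let $\alpha_i$ be the string formed by the bits $a_i$ at depths $2,\dots,h$. By (5), the field $\side$ is correct at every non-root node $v$, and $i\in I(v)$ if and only if the address of $v$ is a prefix of $\alpha_i$. So exactly one leaf on each side holds token $i$, and these two leaves are twins. By (6), $\sigma_i$ is the value of the one on side $\sB$. The directions used in (7) are therefore the true directions, which proves (i).

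For (ii), let $\alpha_0$ be the address of $u$. Let $\alpha_1,\dots,\alpha_\Delta$ list the addresses of its neighbors in $\Gamma$, padded with copies of $\alpha_0$. Let $\sigma_i$ be the value of the leaf of side $\sB$ with address $\alpha_i$. Define $\side$, $I$ and $a$ as in the previous paragraph, with the bits $a_i$ equal to $0$ at depths $0$ and $1$, and arbitrary $\side$ and $I$ at the root. All constraints hold.
\end{proof}

\subsection{Upper Bounds}

\paragraph{Handling invalid instances.}
All of our algorithms start in the same way. Each node decides in $O(1)$ rounds whether it is faulty. (The randomized algorithm first draws identifiers, which are distinct with probability at least $1-n^{-2}$.) Faulty nodes output $\mathsf{Error}$ and start a breadth-first search along vertical edges that lasts $2\lfloor\log n\rfloor+2$ rounds. Any other node that is reached points to a neighbor from which it was first reached.

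If the instance is invalid, then by Lemma~\ref{lem:structure} every node is reached, and the output satisfies all constraints. If it is valid, then no node is reached, and all nodes know that they are in a tower of height $h\le\log n$. In $O(\log n)$ more rounds, every node learns $h$ and the side and address of itself and of its neighbors. From now on we assume that we are in this case.

In the \LOCAL model, the root can now collect the entire tower, choose a light leaf, and broadcast a solution, all in $O(\log n)$ deterministic rounds.

\begin{lemma}\label{lem:rand}
The problem $\Pi$ can be solved in $O(\log n)$ rounds by a randomized \CONGEST algorithm.
\end{lemma}
\begin{proof}
To \emph{look up} a leaf, the root sends its side and address down the tree. The leaf sends back its value, the labels of its edges, and the sides and addresses of its horizontal neighbors. Both messages have $O(\log n)$ bits. Lookups that start in different rounds never use the same edge in the same direction at the same time. Hence $t$ lookups take $O(t+h)$ rounds.

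The root samples $\lceil2(\Delta+1)\ln n\rceil$ leaves of side $\sA$ independently and uniformly, and looks them up. It then looks up the twins of these leaves and the twins of their neighbors in $\Gamma$. Now it knows which of the samples are light. By Observation~\ref{obs:dense}, at least one is light with probability at least $1-n^{-2}$. The root broadcasts the $O(\log n)$ bits required by Lemma~\ref{lem:meaning}(ii). The total failure probability is at most $2n^{-2}\le1/n$.
\end{proof}

\begin{lemma}\label{lem:detupper}
The problem $\Pi$ can be solved in $O(n/\log^2n)$ rounds by a deterministic \CONGEST algorithm.
\end{lemma}
\begin{proof}
If $h<\frac12\log n$, the tower has $O(\sqrt n)$ nodes and the root collects it. Otherwise we deliver to every leaf of side $\sA$ the value of its twin.

Group the leaves of side $\sB$ into $O(n/\log n)$ blocks, each formed by a subtree of height $\lfloor\log h\rfloor$. The address and the values of a block fit in one message. Assign the blocks cyclically to the depths between $h/4$ and $h/2$. The message of a block climbs to its ancestor at the assigned depth, is broadcast within that level, and descends from the twin of that ancestor to the twins of its leaves.

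Every vertical edge that is used lies below depth $h/4$, so it carries $O(n^{3/4})$ messages. Every level that is used is connected, has at most $\sqrt n$ nodes, and receives $O(n/\log^2n)$ messages. With pipelining over a spanning tree of each level, the delivery takes $O(n/\log^2n)$ rounds in total.

After one more exchange, each node of $\Gamma$ knows whether it is light. The root learns the address of a light leaf by a convergecast and finishes as in Lemma~\ref{lem:rand}.
\end{proof}

\subsection{Lower Bound}

Fix the graphs $X_0,X_1,\dots$ of Theorem~\ref{thm:mss} for $D=64$. Let $X=(V,E)$ be one of them, with $N$ nodes and $m=32N$ edges. We call its two color classes \emph{left} and \emph{right}.

\begin{definition}[The game on $X$]
Alice holds $x\in\{1,\dots,R\}^E$ and Bob holds $y\in\{1,\dots,R\}^E$. Edge $e$ is directed from left to right if $x_e=y_e$, and from right to left otherwise. A node is \emph{weak} if its outdegree is at most $33$. The players must agree on a weak node.
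\end{definition}

\begin{lemma}\label{lem:game}
Every deterministic protocol for the game on $X$ communicates at least $6N$ bits in the worst case.
\end{lemma}

We prove this in Section~\ref{ssec:game}. First we use it to obtain the lower bound for $\Pi$.

\begin{lemma}\label{lem:lower}
Every deterministic algorithm that solves $\Pi$ with messages of at most $\beta\ge1$ bits needs $\Omega(n/(\beta\log n))$ rounds.
\end{lemma}
\begin{proof}
Let $n$ be large, and let $h\ge8$ be the largest integer with $2^{h+1}-1\le n$. Take a complete binary tree of height $h$. Side $\sA$ has $2^{j-1}$ nodes at depth $j$. Add the following horizontal edges, keeping one copy of any edge that arises twice.
\begin{itemize}[noitemsep]
\item At each depth, join consecutive nodes of the whole level, from left to right, into a path.
\item At each depth $j\le7$, join the nodes of side $\sA$ into a clique.
\item At depth $8$, place $X_0=K_{64,64}$ on side $\sA$, between the $0$-children and the $1$-children.
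\item At depth $8+i$ for $i\ge1$, place $X_i$ on side $\sA$, so that the two copies of a node of $X_{i-1}$ are its two children.
\end{itemize}
The maximum degree is at most $64+2+3=\Delta$.

Every node is sound. Conditions (a) and (b) are clear, and siblings are consecutive on their path, which gives (c). A path edge lies above a path edge, unless it joins leaves, and the parents of its endpoints are equal or consecutive. A clique edge lies above a clique edge or an edge of $X_0$. The endpoints of a clique edge or of an edge of $X_0$ have parents that are equal or adjacent in a clique. An edge of $X_i$ lies above its two lifts, unless it joins leaves, and for $i\ge1$ it lies below an edge of $X_{i-1}$. This gives (d) and (e).

The leaves of side $\sA$ carry the graph $X=X_{h-8}$, which has $N=2^{h-1}\ge n/8$ nodes. We encode an input $(x,y)$ of the game on $X$. For a left node $u$ with edges $e_1,\dots,e_{64}$, give the twin of $u$ the value $(y_{e_1},\dots,y_{e_{64}})$. Label $e_j$ with $\mathsf{Tail}(\{\xi\in\Sigma:\xi_j=x_{e_j}\})$ at $u$ and with $\mathsf{Head}$ at its other end. Fix all remaining values, the labels of the other horizontal edges, the identifiers and the port numbers independently of $x$ and $y$.

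The edges of $X$ now have the same directions in $\Gamma$ as in the game. A node has degree at most $66$ in $\Gamma$, so every light node is weak.

Suppose that an algorithm solves $\Pi$ in $T$ rounds. Alice simulates the root and side $\sA$, whose inputs depend only on $x$. Bob simulates side $\sB$, whose inputs depend only on $y$. Exactly $h+1$ edges join their parts: one at the root and one in each of the $h$ lower levels. So each round costs at most $2(h+1)(\beta+1)$ bits. At the end, Alice announces the leaf of side $\sA$ that holds token $0$, which is weak by Lemma~\ref{lem:meaning}(i). Lemma~\ref{lem:game} gives
\[
2(h+1)(\beta+1)\,T+h\ \ge\ 6N\ \ge\ 3n/4 .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:game}: Finding a Weak Node Is Hard}\label{ssec:game}

We encode an orientation of $X$ as $z\in\{\pm1\}^E$, where $z_e=1$ means left to right. Every function $f\colon\{\pm1\}^E\to\mathbb R$ has a unique expansion $f=\sum_{S\subseteq E}\hat f(S)\chi_S$, where $\chi_S(z)=\prod_{e\in S}z_e$. We say that $f$ has \emph{order at least $t$} if $\hat f(S)=0$ whenever $|S|<t$.

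The plan is to construct a function with constant term $1$ that agrees with a function of high order wherever any given node is weak. The first property will give a matrix of large rank. The second will show that this matrix has small rank on each rectangle of a protocol.

\begin{claim}\label{cl:local}
For each node $v$ there is a function $g_v$ of order at least $31$ that depends only on the edges at $v$ and equals $-1$ whenever $v$ is weak.
\end{claim}
\begin{proof}
Consider functions of the $64$ edges at $v$. Let $Y$ be the set of orientations of these edges in which at most $30$ enter $v$. Node $v$ is weak exactly outside $Y$.

A multilinear polynomial of degree at most $30$ that vanishes on $Y$ is zero. To see this, write it in the $0/1$ variables that indicate entering edges. If it had an inclusion-minimal monomial with a nonzero coefficient, it would be nonzero at the point of $Y$ where exactly the edges of that monomial enter $v$.

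Consequently, every linear functional on polynomials of degree at most $30$ is a linear combination of evaluations at points of $Y$. Apply this to the uniform expectation. We obtain a function $\psi$ supported on $Y$ such that $\mathbb E[\psi\chi_S]=\mathbb E[\chi_S]$ for all $|S|\le30$. Thus $\hat\psi(\emptyset)=1$ and $\hat\psi(S)=0$ for $1\le|S|\le30$. Take $g_v=\psi-1$.
\end{proof}

\begin{claim}\label{cl:global}
There are functions $P$ and $Q_v$, for $v\in V$, such that $\hat P(\emptyset)=1$, each $Q_v$ has order at least $7N/8$, and $P(z)=Q_v(z)$ whenever $v$ is weak in $z$.
\end{claim}
\begin{proof}
Let $U\subseteq V$ with $|U|\le N/8$, and let $e(U)$ be the number of edges inside $U$. The second eigenvalue of $X$ is less than $16$. Splitting the indicator vector of $U$ into a constant part and an orthogonal part gives
\[
2e(U)\le64|U|^2/N+16|U|\le24|U| .
\]
Let $g_U=\prod_{v\in U}g_v$. It is a linear combination of products $\prod_{v\in U}\chi_{S_v}$, where $S_v$ is a set of at least $31$ edges at $v$. Such a product is $\chi_S$, where $S$ consists of the edges that lie in exactly one $S_v$. Only an edge inside $U$ can lie in two of them, so $|S|\ge31|U|-2e(U)\ge7|U|$. Hence $g_U$ has order at least $7|U|$.

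The number $N/8$ is an integer. Define
\[
P=\sum_{|U|\le N/8}g_U,\qquad Q_v=\sum_{|U|=N/8,\ v\notin U}g_U .
\]
Only $g_\emptyset=1$ contributes to $\hat P(\emptyset)$, and $Q_v$ has order at least $7N/8$. If $v$ is weak, then $g_v=-1$. In that case $g_U$ cancels $g_{U\cup\{v\}}$ for every $U$ with $v\notin U$ and $|U|<N/8$, and the terms of $P$ that remain are those of $Q_v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Let $z(x,y)$ be the orientation defined by the inputs $x$ and $y$. For a function $f$, define the $R^m\times R^m$ matrix
\[
M_f[x,y]=f(z(x,y))\cdot\chi_E(z(x,y)).
\]
Let $\mathbf I$ and $\mathbf J$ be the $R\times R$ identity and all-ones matrices. The matrix $2\mathbf I-\mathbf J$ has $1$ on the diagonal and $-1$ elsewhere, and $\chi_S\chi_E=\chi_{E\setminus S}$. Therefore
\[
M_f=\sum_{S\subseteq E}\hat f(S)\,C_S,
\]
where $C_S$ is the tensor product over $e\in E$ whose factor is $\mathbf J$ for $e\in S$ and $2\mathbf I-\mathbf J$ for $e\notin S$.

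Let $Z\subseteq\mathbb R^R$ be the subspace of vectors with coordinate sum zero. On $Z^{\otimes E}$, every $C_S$ with $S\ne\emptyset$ vanishes, while $C_\emptyset$ is multiplication by $2^m$. Since $\hat P(\emptyset)=1$,
\[
\rank M_P\ge(R-1)^m\ge(R/2)^m .
\]
On the other hand, $\rank C_S\le R^{m-|S|}$ because $\mathbf J$ has rank one. Since $Q_v$ has order at least $7N/8$,
\[
\rank M_{Q_v}\le2^mR^{m-7N/8}.
\]

A deterministic protocol that communicates at most $\kappa$ bits partitions the input pairs into at most $2^\kappa$ combinatorial rectangles, each with a fixed answer. On a rectangle with answer $v$, the node $v$ is always weak, so $M_P$ and $M_{Q_v}$ agree there. By subadditivity of rank,
\[
(R/2)^m\le\rank M_P\le2^\kappa\cdot2^mR^{m-7N/8}.
\]
With $R=2^{80}$ and $m=32N$, this gives $2^\kappa\ge R^{7N/8}/4^m=2^{70N-64N}=2^{6N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
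The deterministic \LOCAL algorithm was given before Lemma~\ref{lem:rand}, and the two \CONGEST algorithms are Lemmas~\ref{lem:rand} and~\ref{lem:detupper}. The lower bound is Lemma~\ref{lem:lower} with $\beta=O(\log n)$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AR01} M.~Alekhnovich and A.~Razborov. Lower bounds for polynomial calculus: non-binomial case. FOCS 2001.
\bibitem{Alo91} N.~Alon. A parallel algorithmic version of the local lemma. \emph{Random Structures \& Algorithms} 2(4), 1991.
\bibitem{BBOS20} A.~Balliu, S.~Brandt, D.~Olivetti, and J.~Suomela. How much does randomness help with locally checkable problems? PODC 2020.
\bibitem{BCMOS21} A.~Balliu, K.~Censor-Hillel, Y.~Maus, D.~Olivetti, and J.~Suomela. Locally checkable labelings with small messages. DISC 2021. arXiv:2105.05574.
\bibitem{BGK25} A.~Balliu, M.~Ghaffari, F.~Kuhn, A.~Modanese, D.~Olivetti, M.~Rabie, J.~Suomela, and J.~Uitto. Shared randomness helps with local distributed problems. ICALP 2025.
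\bibitem{BKM20} P.~Bamberger, F.~Kuhn, and Y.~Maus. Efficient deterministic distributed coloring with small bandwidth. PODC 2020.
\bibitem{Bec91} J.~Beck. An algorithmic approach to the Lov\'asz local lemma.~I. \emph{Random Structures \& Algorithms} 2(4), 1991.
\bibitem{BFH16} S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela, and J.~Uitto. A lower bound for the distributed Lov\'asz local lemma. STOC 2016.
\bibitem{CKP17} K.~Censor-Hillel, S.~Khoury, and A.~Paz. Quadratic and near-quadratic lower bounds for the CONGEST model. DISC 2017.
\bibitem{CPS20} K.~Censor-Hillel, M.~Parter, and G.~Schwartzman. Derandomizing local distributed algorithms under bandwidth restrictions. \emph{Distributed Computing} 33, 2020.
\bibitem{CKP19} Y.-J.~Chang, T.~Kopelowitz, and S.~Pettie. An exponential separation between randomized and deterministic complexity in the LOCAL model. \emph{SIAM J. Comput.} 48(1), 2019.
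\bibitem{CP19} Y.-J.~Chang and S.~Pettie. A time hierarchy theorem for the LOCAL model. \emph{SIAM J. Comput.} 48(1), 2019.
\bibitem{DHK12} A.~Das Sarma, S.~Holzer, L.~Kor, A.~Korman, D.~Nanongkai, G.~Pandurangan, D.~Peleg, and R.~Wattenhofer. Distributed verification and hardness of distributed approximation. \emph{SIAM J. Comput.} 41(5), 2012.
\bibitem{dRMN20} S.~F.~de Rezende, O.~Meir, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and M.~Vinyals. Lifting with simple gadgets and applications to circuit and proof complexity. FOCS 2020. arXiv:2001.02144.
\bibitem{EL75} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, 1975.
\bibitem{FG17} M.~Fischer and M.~Ghaffari. Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy. DISC 2017.
\bibitem{FGH26} M.~Flin, M.~Ghaffari, M.~M.~Halld\'orsson, Y.~Maus, and A.~Nolin. LOCAL LLL in $\mathrm{poly}(\log\log n)$ rounds. arXiv:2610.17133, 2026.
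\bibitem{GHK18} M.~Ghaffari, D.~G.~Harris, and F.~Kuhn. On derandomizing local distributed algorithms. FOCS 2018.
\bibitem{GKM17} M.~Ghaffari, F.~Kuhn, and Y.~Maus. On the complexity of local distributed graph problems. STOC 2017.
\bibitem{HMP24} M.~M.~Halld\'orsson, Y.~Maus, and S.~Peltonen. Distributed Lov\'asz local lemma under bandwidth limitations. arXiv:2405.07353, 2024.
\bibitem{Kai03} V.~A.~Kaimanovich. Random walks on Sierpi\'nski graphs: hyperbolicity and stochastic homogenization. In \emph{Fractals in Graz 2001}, Birkh\"auser, 2003.
\bibitem{Lin92} N.~Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.} 21(1), 1992.
\bibitem{LNNW95} L.~Lov\'asz, M.~Naor, I.~Newman, and A.~Wigderson. Search problems in the decision tree model. \emph{SIAM J. Discrete Math.} 8(1), 1995.
\bibitem{MSS15} A.~W.~Marcus, D.~A.~Spielman, and N.~Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. \emph{Annals of Mathematics} 182(1), 2015.
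\bibitem{MU21} Y.~Maus and J.~Uitto. Efficient CONGEST algorithms for the Lov\'asz local lemma. DISC 2021. arXiv:2108.02638.
\bibitem{NS95} M.~Naor and L.~Stockmeyer. What can be computed locally? \emph{SIAM J. Comput.} 24(6), 1995.
\bibitem{New91} I.~Newman. Private vs.\ common random bits in communication complexity. \emph{Information Processing Letters} 39(2), 1991.
\bibitem{PR18} T.~Pitassi and R.~Robere. Lifting Nullstellensatz to monotone span programs over any field. STOC 2018.
\bibitem{Raz90} A.~Razborov. Applications of matrix methods to the theory of lower bounds in computational complexity. \emph{Combinatorica} 10(1), 1990.
\bibitem{RG20} V.~Rozho\v{n} and M.~Ghaffari. Polylogarithmic-time deterministic network decomposition and distributed derandomization. STOC 2020.
\end{thebibliography}

\end{document}
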